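\documentclass[10pt]{amsart}
\usepackage[a4paper,marginratio=1:1]{geometry}
\usepackage{amssymb,bm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\br}{\bm{r}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\conj}[1]{\overline{#1}}
\DeclareMathOperator{\ad}{ad}

\title[Supercritical CR GJMS operators]{Supercritical GJMS operators of integrable and partially integrable CR manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

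\begin{document}

\begin{abstract}
We determine the orders for which CR GJMS operators exist.
On partially integrable CR manifolds of dimension $2n+1\ge5$, the operator of order $2k$ exists
if and only if $k\le n+1$ or $k\equiv n\pmod 2$.
On integrable CR manifolds, it exists for every $k$.
Both statements are special cases of a classification that covers all density weights and all signatures.
It shows that the weights left out of the construction of Gover and Graham
can all be filled in when the structure is integrable, and that none of them can be
in the partially integrable category.
\end{abstract}

\maketitle

\section*{Introduction}

The invariant differential operators on the homogeneous model of a parabolic geometry can be found
by representation theory. Which of them persist on curved manifolds is a separate question.
For powers of the Laplacian in conformal geometry, the answer is complete.
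Graham, Jenne, Mason, and Sparling~\cite{GJMS} constructed the operators of all orders in odd dimensions,
and those of order at most the dimension in even dimensions.
Graham~\cite{Gr92} in the first case, and Gover and Hirachi~\cite{GH} in general,
proved that no others exist in even dimensions greater than two.
This article gives the corresponding answer in CR geometry.

The flat CR operators are indexed by the pairs $(w,w')$ for which $w-w'$ is an integer and
$k=n+1+w+w'$ is a positive integer. On the Heisenberg group of dimension $2n+1$ they are
\begin{equation}\label{eq:model}
	P^0_{w,w'}=\prod_{j=0}^{k-1}\bigl(\Delta_b+i(w'-w+k-1-2j)T\bigr)\colon
	\cE(w,w')\longrightarrow\cE(w-k,w'-k),
\end{equation}
where $\Delta_b$ is the sub-Laplacian, $T$ the Reeb vector field, and $\cE(w,w')$ the space of CR densities.
Let us call $(w,w')$ \emph{exceptional} if $w,w'\in\bN_0=\{0,1,2,\dots\}$ and $(w,w')\ne(0,0)$.
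Gover and Graham~\cite{GG} extended $P^0_{w,w'}$ to all integrable CR manifolds for every nonexceptional weight,
and for every weight when $n=1$.
For $w=w'$, scattering-theoretic constructions were given by Hislop, Perry, and Tang~\cite{HPT} when $k\le n+1$
and by Marugame~\cite{Mar} when $n=1$.
Gover and Hirachi~\cite[\S1]{GH} asked whether the result of~\cite{GG} is sharp.
The only exceptional weight that we know to have been treated for $n\ge2$ is $(1,1)$,
where Hirachi, Marugame, and Matsumoto~\cite{HMM} obtained an operator of order $2n+6$
by linearizing the obstruction function of the complex Monge--Amp\`ere equation.

The parabolic geometries modeled on the CR sphere are, however, the \emph{partially integrable} CR structures.
In this larger category, Matsumoto~\cite[Theorem 0.1]{Mat16} constructed the operators with $w=w'$
in the range $k\le n+1$, using approximately Einstein asymptotically complex hyperbolic metrics.
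The bound is imposed by the ambiguity of those metrics.
Our first theorem replaces it with the exact range of existence.
Here and below, Levi forms are nondegenerate and of any fixed signature;
natural operators are defined in Subsection~\ref{subsec:basic}.

\begin{thm}\label{thm:GJMS}
	Let $n\ge2$, $k\ge1$, and $w=(k-n-1)/2$. Consider CR-invariant natural differential operators
	$P_{2k}\colon\cE(w,w)\longrightarrow\cE(w-k,w-k)$ of the form
	\begin{equation*}
		P_{2k}=\prod_{j=0}^{k-1}\bigl(\Delta_b+i(k-1-2j)T\bigr)
		+(\text{terms of Heisenberg order $\le 2k-1$}).
	\end{equation*}

	(1) On partially integrable CR manifolds of dimension $2n+1$, such an operator exists
	if and only if $k\le n+1$ or $k\equiv n\pmod 2$.

	(2) On integrable CR manifolds of dimension $2n+1$, such an operator exists for every $k$.

	In every case of existence, $P_{2k}$ can be chosen real and formally self-adjoint.
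\end{thm}

Thus the orders $k=n+3$, $n+5$, $n+7$, $\dots$ separate the two categories.
The same dichotomy holds for general weights.
By a \emph{curved analogue} of $P^0_{w,w'}$ we mean a CR-invariant natural differential operator
that reduces to \eqref{eq:model} on the Heisenberg group.

\begin{thm}\label{thm:all_weights}
	Let $n\ge1$, and suppose that $w-w'\in\mathbb{Z}$ and that $k=n+1+w+w'$ is a positive integer.

	(1) On integrable CR manifolds, $P^0_{w,w'}$ has a formally self-adjoint curved analogue.

	(2) If $(w,w')$ is not exceptional, the same is true on partially integrable CR manifolds.

	(3) If $(w,w')$ is exceptional and $n\ge2$, then every CR-invariant natural differential operator
	$\cE(w,w')\longrightarrow\cE(w-k,w'-k)$ on partially integrable CR manifolds vanishes on the Heisenberg group.
	In particular, $P^0_{w,w'}$ has no curved analogue in this category.
\end{thm}

No case remains, because every almost CR structure in dimension three is integrable.
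The substance of the theorem lies in parts (1) and (3).
Part (2), proved in Subsection~\ref{subsec:partial}, is Matsumoto's theorem when $(w,w')=(0,0)$.
For the other weights it comes from transferring the tractor formula of~\cite{GG} to Cartan geometries
by an observation of Eastwood and Slov\'ak~\cite{ES}.

Part (1) is proved in Subsection~\ref{subsec:integrable}.
The key point is that the critical power $\Box^{n+1}$ of the ambient Laplacian,
acting on ambient \emph{tensors} of weight $(0,0)$, does not see the ambiguity of Fefferman's defining function.
The ambiguity enters the Christoffel symbols at a dangerous order, but the K\"ahler condition
turns its contribution into a multiple of the weight.
We can therefore apply the curved translation principle of Eastwood and Rice~\cite{ER}, in the form used in~\cite{GG},
with the critical operator in place of the sub-Laplacian.
The closest precedent is the appendix to~\cite{HMM} by Gover and Hirachi, where the operator of weight $(1,1)$
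is written with the ambient connection and its dependence on the defining function is examined.

Part (3) is proved in Section~\ref{sec:nonexistence}.
As in~\cite{Gr92,GH}, the obstruction appears at first order in a deformation of the flat structure,
but we detect it in a different way.
For an exceptional weight, the kernel of $P^0_{w,w'}$ contains a nontrivial finite-dimensional representation.
We restrict the linearization of a hypothetical curved analogue to this representation and contract with the Casimir element.
This explicit translation to the trivial representation produces invariant functionals on $1$-forms,
which an elementary computation shows to vanish where they must not.

\section{Natural operators on CR densities}

\subsection{Basic definitions}\label{subsec:basic}

We follow the conventions of~\cite[\S1]{Mat16}.
An almost CR structure $T^{1,0}M$ on a manifold of dimension $2n+1$ is \emph{partially integrable}
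if brackets of its sections lie in $\bC H=T^{1,0}M\oplus\conj{T^{1,0}M}$.
We assume that $H$ is a contact distribution and that $H^\perp$ is oriented, and we use only positive contact forms.
A contact form $\theta$ determines the Levi form $h_{\alpha\bar\beta}$, the Reeb vector field $T$,
and the Tanaka--Webster connection $\nabla$, with torsion tensor $A$ and curvature tensor $R$.
The Nijenhuis tensor is $N$, and $\Delta_b=-(\nabla_\alpha\nabla^\alpha+\nabla^\alpha\nabla_\alpha)$.
In the \emph{Heisenberg order} of an operator, a derivative along $H$ counts one and a derivative along $T$ counts two.

Let $E(-1,0)$ be an $(n+2)$-nd root of the canonical bundle $K=\bigwedge^{n+1}(\conj{T^{1,0}M})^\perp$,
and let $\cN$ be the complement of its zero section.
For $w-w'\in\mathbb{Z}$, the space $\cE(w,w')$ consists of the functions on $\cN$ that are homogeneous of degree $(w,w')$.
A root exists locally, and $\cE(w,w)$ does not depend on it.
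Sections of $\bC(TM/H)$ are identified with $\cE(1,1)$, and volume densities with $\cE(-n-1,-n-1)$.

\begin{dfn}
	A linear differential operator $P\colon\cE(w,w')\longrightarrow\cE(w-k,w'-k)$ is \emph{natural} if
	$Pu$ is a universal linear combination of complete contractions, by the weighted Levi form,
	of a covariant derivative of $u$ with covariant derivatives of $N$, $A$, $R$, and their conjugates.
	It is \emph{CR-invariant} on a class of structures if it is independent of $\theta$ for every structure in that class.
\end{dfn}

Give weight one to $\nabla_\alpha$, $\nabla_{\bar\alpha}$, $N$ and weight two to $\nabla_T$, $A$, $R$.
Every term of $P$ then has total weight $2k$.
Hence the terms containing $N$, $A$, or $R$ have Heisenberg order at most $2k-1$.
Modulo such terms, $P$ is a homogeneous polynomial of degree $k$ in $\Delta_b$ and $\nabla_T$,
which can be read off on the Heisenberg group.
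In particular, the operators in Theorem~\ref{thm:GJMS} are exactly the curved analogues of $P^0_{w,w}$.

If $k=n+1+w+w'$, then $\int(Pu)\bar v$ is invariantly defined for $u,v\in\cE(w,w')$ with compact support.
The formal adjoint $P^*$ of a CR-invariant natural operator is therefore another one between the same spaces.
Since \eqref{eq:model} is self-adjoint, a curved analogue $P$ may be replaced with $(P+P^*)/2$.
When $w=w'$ we may also take the real part.
We need not discuss these two properties again.

\subsection{Heisenberg group}

Fix a diagonal matrix $h_{\alpha\bar\beta}$ with entries $\pm1$,
and write $z_\alpha=h_{\alpha\bar\beta}\conj{z^\beta}$ and $|z|^2=z^\alpha z_\alpha$.
We realize the Heisenberg group as
\begin{equation*}
	\cH=\{(z,x)\in\bC^n\times\bC\mid x+y+|z|^2=0\},\qquad y=\bar x,
\end{equation*}
with origin $o$ and coordinates $(z,t)$, where $t=\operatorname{Im}x$.
For the standard contact form,
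\begin{equation*}
	T=\frac{\partial}{\partial t},\qquad
	Z_\alpha=\frac{\partial}{\partial z^\alpha}+\frac i2z_\alpha T,\qquad
	Z^\alpha=\frac{\partial}{\partial z_\alpha}-\frac i2z^\alpha T
\end{equation*}
form a parallel frame, and $[Z_\alpha,Z^\beta]=-i\delta_\alpha^\beta T$.
The bundle $T^{1,0}\cH$ is spanned by the $Z_\alpha$.
Polynomials on $\cH$ are graded by $\deg z^\alpha=\deg z_\alpha=1$ and $\deg t=2$.

\section{Tangential operators on the ambient space}

\subsection{Ambient metric}

Let $M\subset\bC^{n+1}$ be a Levi nondegenerate real hypersurface, and let $(z^1,\dots,z^n,z^\infty)$ be the coordinates.
On $\bC^*\times\bC^{n+1}$ we use the homogeneous coordinates
\begin{equation*}
	\xi^0=\lambda,\qquad\xi^\alpha=\lambda z^\alpha,\qquad\xi^\infty=\lambda z^\infty,
\end{equation*}
indexed by $I,J,\dots$.
We identify $\cN$ with $\bC^*\times M$ so that $(\lambda,z)$ is a root of
$\lambda^{n+2}dz^1\wedge\dots\wedge dz^n\wedge dz^\infty$.
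Consider defining functions $\br$ of $\cN$ that are homogeneous of degree $(1,1)$,
with the sign for which the Levi form of $\br$ is that of a positive contact form.
Put $g_{I\bar J}=\partial_I\partial_{\bar J}\br$ and $\mathcal{J}(\br)=|\det(g_{I\bar J})|$.

Fefferman~\cite{Fef} showed that $\br$ can be chosen with $\mathcal{J}(\br)=1+O(\br^{n+2})$,
and that this determines $\br$ modulo $O(\br^{n+3})$. His proof uses only the nondegeneracy of the Levi form.
Starting from any $\br_0$, one obtains such a \emph{Fefferman defining function} $\br=\br_{n+2}$ by
\begin{equation}\label{eq:iteration}
	\br_1=\mathcal{J}(\br_0)^{-1/(n+2)}\br_0,\qquad
	\br_j=\br_{j-1}\left(1+\frac{1-\mathcal{J}(\br_{j-1})}{j(n+3-j)}\right)\quad(2\le j\le n+2).
\end{equation}
The indefinite K\"ahler metric $g$, defined near $\cN$, is the \emph{ambient metric}.

An \emph{ambient tensor of weight $(p,q)$} will be a smooth tensor field $s$ with only unbarred indices,
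upper or lower, whose components in the coordinates $\xi^I$ are homogeneous of degree $(p,q)$.
On such tensors the Levi-Civita connection is given by
$\tilde\nabla_{\bar J}=\partial_{\bar J}$ and $\tilde\nabla_I=\partial_I+\Gamma_I$,
where $\Gamma_{IJ}^K=g^{K\bar L}\partial_Ig_{J\bar L}$. We set
\begin{equation*}
	\eta_I=\partial_I\br,\qquad
	\tilde\nabla^I=g^{I\bar J}\partial_{\bar J},\qquad
	\Box=g^{I\bar J}(\partial_I+\Gamma_I)\partial_{\bar J}.
\end{equation*}
Homogeneity gives $\xi^I\Gamma_I=0$, $\tilde\nabla^I\br=\xi^I$, and $g^{I\bar J}\eta_I=\conj{\xi^J}$.
Consequently, for $s$ of weight $(p,q)$,
\begin{align}
	\label{eq:comm1}
	\Box(\br^js)&=j(n+1+j+p+q)\br^{j-1}s+\br^j\Box s,\\
	\label{eq:comm2}
	\Box^m(\br s)&=m(n+3-m+p+q)\Box^{m-1}s+\br\Box^ms.
\end{align}
The ambient forms of the tractor $D$-operators of~\cite{GG} are
\begin{equation*}
	\bD_Is=(n+p+q)\tilde\nabla_Is-\eta_I\Box s,\qquad
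	\bD^Is=(n+p+q)\tilde\nabla^Is-\xi^I\Box s.
\end{equation*}
They have weights $(p-1,q)$ and $(p,q-1)$, respectively.
The next lemma is the standard argument of~\cite{GJMS}.

\begin{lem}\label{lem:tangential}
	Let $s$ be an ambient tensor of weight $(p,q)$.

	(1) The restrictions of $\bD_Is$ and $\bD^Is$ to $\cN$ depend only on $s|_\cN$.

	(2) If $m=n+1+p+q$ is a positive integer, then $(\Box^ms)|_\cN$ depends only on $s|_\cN$.
	Moreover, $s$ can be modified off $\cN$ so that $\Box s=\br^{m-1}v$ with $v$ smooth, and then
	$\Box^ms=(-1)^{m-1}(m-1)!^2\,v$ on $\cN$.
\end{lem}

\begin{proof}
	If $s=\br s'$, then $s'$ has weight $(p-1,q-1)$.
	On $\cN$ we have $\tilde\nabla_Is=\eta_Is'$, $\tilde\nabla^Is=\xi^Is'$, and $\Box s=(n+p+q)s'$.
	This proves (1), and \eqref{eq:comm2} proves the first claim of (2).
	By \eqref{eq:comm1}, adding $\br^js'$ to $s$ changes $\Box s$ by $j(m-j)\br^{j-1}s'+O(\br^j)$.
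	Taking $j=1,\dots,m-1$ in turn, we achieve $\Box s=\br^{m-1}v$.
	Finally, \eqref{eq:comm1} gives $\Box^{m-1}(\br^{m-1}v)=\prod_{j=1}^{m-1}j(j-m)\cdot v$ on $\cN$.
\end{proof}

Now let $k=n+1+w+w'$, and let $a,b\in\bN_0$ satisfy $a+b\le k-1$. For $u\in\cE(w,w')$ we define
\begin{equation}\label{eq:Pab}
	\cP_{a,b}u=\bD^{I_1}\cdots\bD^{I_a}\bD_{J_1}\cdots\bD_{J_b}\,
	\Box^{k-a-b}\,\bD^{J_b}\cdots\bD^{J_1}\bD_{I_a}\cdots\bD_{I_1}u.
\end{equation}
The power of $\Box$ acts on a tensor of weight $(w-a,w'-b)$, so every factor is tangential to $\cN$.
Thus $\cP_{a,b}$ maps $\cE(w,w')$ to $\cE(w-k,w'-k)$. In general it depends on the choice of $\br$.

\subsection{Computation on the flat model}\label{subsec:flat}

For $M=\cH$ we take $z^\infty=x$ and $\br=|\lambda|^2\rho$, where $\rho=x+y+|z|^2$. Then
\begin{equation*}
	(\eta_0,\eta_\alpha,\eta_\infty)=\bar\lambda\,(y,z_\alpha,1),\qquad
	\br=\xi^I\eta_I,\qquad
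	\Box=\frac{\partial^2}{\partial\xi^I\partial\eta_I}.
\end{equation*}
Let $G$ be the special unitary group of the hermitian form $\br$, and $G_o$ the stabilizer of the null line over $o$.
The operators $\bD_I$, $\bD^I$, and $\Box$ are $G$-invariant.
We trivialize $\cE(w,w')$ over $\cH$ by $\lambda^w\bar\lambda^{w'}$.

In the coordinates $(z,t,\rho)$, the operator $\Box$ acts on functions of weight $(w,w')$ as
\begin{equation*}
	-\tfrac12L+(k-1)\partial_\rho-\rho\,\partial_\rho^2-\tfrac14\rho T^2,\qquad L=\Delta_b+i(w'-w)T.
\end{equation*}
Solving in powers of $\rho$ as in Lemma~\ref{lem:tangential}, we find that $(-2\Box)^k$ induces $q_k$, where
$q_0=1$, $q_1=L$, and $q_l=Lq_{l-1}+(l-1)(k-l+1)T^2q_{l-2}$.
Graham's factorization $q_k=\prod_{j=0}^{k-1}(L+i(k-1-2j)T)$
(see~\cite[\S1]{Gr84} and~\cite[Lemma 3.4]{Mat16}) now gives the known formula
\begin{equation}\label{eq:flat_box}
	(-2\Box)^k=P^0_{w,w'}\qquad\text{on $\cE(w,w')$}.
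\end{equation}
The following computation is of the kind carried out in~\cite[\S4]{GG}.

\begin{lem}\label{lem:constant}
	On $\cH$ we have $(-2)^k\cP_{a,b}=C_{a,b}P^0_{w,w'}$, where
	\begin{equation*}
		C_{a,b}=\prod_{i=0}^{a-1}(i-w)\prod_{j=0}^{b-1}(j-w')\prod_{l=1}^{a+b}(k-l).
	\end{equation*}
\end{lem}

\begin{proof}
	We have $[\Box,\eta_I]=\partial/\partial\xi^I$ and $[\Box,\xi^I]=\partial/\partial\eta_I$.
	Hence, if $s$ has weight $(p,q)$ and $m=n+1+p+q\ge2$ is an integer,
	\begin{equation*}
		\Box^{m-1}\bD_Is=-\eta_I\Box^ms,\qquad\Box^{m-1}\bD^Is=-\xi^I\Box^ms.
	\end{equation*}
	The part of \eqref{eq:Pab} that begins with $\Box^{k-a-b}$ therefore equals
	$(-1)^{a+b}\eta_{I_1}\cdots\eta_{I_a}\xi^{J_1}\cdots\xi^{J_b}\Box^ku$.
	Next, for any $v$ of weight $(p,q)$, the same commutators give
	\begin{equation*}
		\bD^I(\eta_Iv)=(n+q+1)(n+p+q+2)v,\qquad
		\bD_I(\xi^Iv)=(n+p+1)(n+p+q+2)v
	\end{equation*}
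	on $\cN$. If $v$ is $\Box^ku$ multiplied by $i$ factors $\eta$ and $j$ factors $\xi$,
	then $(p,q)=(w-k+j,w'-k+i)$, and the two coefficients are $(i-w)(i+j+1-k)$ and $(j-w')(i+j+1-k)$.
	Removing the factors one at a time and using \eqref{eq:flat_box}, we obtain the result.
\end{proof}

\section{Existence of curved analogues}

\subsection{Partially integrable CR manifolds}\label{subsec:partial}

A partially integrable CR manifold with a choice of $E(-1,0)$ carries a canonical normal Cartan geometry
$(\mathcal{G},\omega)$ of type $(G,G_o)$, and the density bundles are associated to characters of $G_o$;
see~\cite[\S4.2.4]{CS} and~\cite[\S5]{Mat22}.
A contact form reduces the structure group of $\mathcal{G}$, and along this reduction $\omega$ is given by a universal formula
in the Tanaka--Webster connection and the covariant derivatives of $N$, $A$, $R$.
The formula is worked out in~\cite[\S5]{Mat22}.
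We need the following fact from~\cite{ES}, whose short proof we include.

\begin{lem}\label{lem:second_order}
	Every $G$-invariant differential operator of order at most two between homogeneous vector bundles over $G/G_o$
	extends to an invariant operator between the corresponding associated bundles of any Cartan geometry of type $(G,G_o)$.
\end{lem}

\begin{proof}
	Let $\fp$ be the Lie algebra of $G_o$, and write $\tilde X=\omega^{-1}(X)$ for $X$ in the Lie algebra of $G$.
	A section of the bundle associated to a $G_o$-module $\mathbb{U}$ is an equivariant function
	$s\colon\mathcal{G}\longrightarrow\mathbb{U}$. Put $j(s)=(s_0,s_1,s_2)$, where
	\begin{equation*}
		s_0=s,\qquad s_1(X)=\tilde Xs,\qquad s_2(X,X')=\tfrac12(\tilde X\tilde X'+\tilde X'\tilde X)s.
	\end{equation*}
	For $X'\in\fp$ we have $\tilde X's=-X'\cdot s$ and $[\tilde X,\tilde X']=\omega^{-1}([X,X'])$, whatever the curvature. Hence
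	\begin{equation*}
		s_1(X')=-X'\cdot s_0,\qquad s_2(X,X')=-X'\cdot s_1(X)-\tfrac12s_1([X,X'])\qquad(X'\in\fp).
	\end{equation*}
	These equations define a $G_o$-module $\mathbb{J}$, and $j(s)$ is an equivariant function with values in $\mathbb{J}$.
	An element of $\mathbb{J}$ is determined by $s_0$ and the restrictions of $s_1$, $s_2$ to a complement of $\fp$.
	When $\mathcal{G}=G$, these are the derivatives of $s$ up to second order in exponential coordinates.
	So $\mathbb{J}$ is the module of $2$-jets at $o$.
	The given operator is thus $s\longmapsto\Phi\circ j(s)$ for a $G_o$-homomorphism $\Phi$ defined on $\mathbb{J}$,
	and this expression makes sense on every $\mathcal{G}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all_weights} (2)]
	For $(w,w')=(0,0)$, take the critical operator $P_{2n+2}$ of~\cite[Theorem 0.1]{Mat16}.
	Otherwise $w\notin\bN_0$ or $w'\notin\bN_0$, and we set $(a,b)=(k-1,0)$ or $(a,b)=(0,k-1)$ accordingly.
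	Then $C_{a,b}\ne0$ and $k-a-b=1$.
	On the flat model, \eqref{eq:Pab} is therefore a composition of $G$-invariant operators of order at most two
	between homogeneous bundles.
	Extend each of them by Lemma~\ref{lem:second_order}.
	The composition is CR-invariant, and it is natural by the formula for $\omega$ recalled above.
	By Lemma~\ref{lem:constant}, a constant multiple of it is a curved analogue of $P^0_{w,w'}$.
\end{proof}

\subsection{Integrable CR manifolds}\label{subsec:integrable}

For $w,w'\in\bN_0$, the constant $C_{a,b}$ is nonzero only if $a\le w$ and $b\le w'$.
The smallest power of $\Box$ available in \eqref{eq:Pab} is thus $\Box^{n+1}$, which occurs for $(a,b)=(w,w')$
and acts on tensors of weight $(0,0)$. The next proposition shows that this power is still admissible.

\begin{prop}\label{prop:independence}
	The following operators along $\cN$ are independent of the choice of a Fefferman defining function:
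	$\bD_I$ and $\bD^I$ on ambient tensors of any weight, and $\Box^{n+1}$ on ambient tensors of weight $(0,0)$.
\end{prop}

\begin{proof}
	Let $\hat\br=\br+O(\br^{n+3})$ be another choice.
	Then $\hat g_{I\bar J}=g_{I\bar J}+\br^{n+1}\phi_{I\bar J}$ with $\phi$ smooth, and so
	\begin{equation*}
		\hat g^{I\bar J}=g^{I\bar J}+O(\br^{n+1}),\qquad
		\hat\Gamma_{IJ}^K=\Gamma_{IJ}^K+\br^n\eta_I\Phi_J{}^K+O(\br^{n+1}),
	\end{equation*}
	where $\Phi_J{}^K=(n+1)g^{K\bar L}\phi_{J\bar L}$.
	As $n\ge1$, the quantities $g$, $\Gamma$, and $\eta$ are unchanged on $\cN$, and hence so are $\bD_I$ and $\bD^I$.

	Let $s$ have weight $(p,q)$, and let $\Phi$ act on its indices in the same way as $\Gamma_I$.
	Since $g^{I\bar J}\eta_I=\conj{\xi^J}$,
	\begin{equation*}
		\hat\Box s-\Box s=\br^n\,\Phi\cdot\conj{\xi^J}\partial_{\bar J}s+O(\br^{n+1})
		=q\,\br^n\,\Phi\cdot s+O(\br^{n+1}).
	\end{equation*}
	If $(p,q)=(0,0)$, the right-hand side is $O(\br^{n+1})$.
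	Use Lemma~\ref{lem:tangential} (2) to arrange that $\Box s=\br^nv$.
	Then $\hat\Box s=\hat\br^n\hat v$ with $\hat v=v$ on $\cN$.
	The same lemma, applied to both metrics, shows that $\hat\Box^{n+1}s=\Box^{n+1}s$ on $\cN$.
\end{proof}

To pass from hypersurfaces to abstract CR manifolds, we express \eqref{eq:Pab} intrinsically.

\begin{lem}\label{lem:natural}
	Let $M\subset\bC^{n+1}$ be a Levi nondegenerate hypersurface and $\theta$ a contact form.
	For a suitable Fefferman defining function, $\cP_{a,b}$ is given by a universal natural expression
	in the Tanaka--Webster connection of $\theta$.
\end{lem}

\begin{proof}
	The Tanaka--Webster connection induces a principal connection on $\cN$.
	Let $\tilde T$ and $\tilde Z_{\bar\alpha}$ be the horizontal lifts of $T$ and of a frame of $\conj{T^{1,0}M}$,
	and let $\mathsf{E}=\xi^I\partial_I$.
	A closed section of $K$ is annihilated by $\nabla_{\bar\alpha}$.
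	Hence the functions $\xi^I|_\cN$ are annihilated by $\tilde Z_{\bar\alpha}$, as well as by $\conj{\mathsf{E}}$.

	By Borel's lemma, there is a $\bC^*$-equivariant map $F$ from a neighborhood of $\cN\times\{0\}$ in
	$\cN\times\mathbb{R}_\tau$ to the ambient space with the Taylor expansion
	\begin{equation*}
		\xi^I\circ F\sim e^{i\tau\tilde T}(\xi^I|_\cN).
	\end{equation*}
	At $\tau=0$, the vector $\partial_\tau F$ is the image of $\tilde T$ under the complex structure, so it is transverse to $\cN$.
	We may thus use $F$ as a coordinate system.
	To infinite order at $\tau=0$, the $(0,1)$-vectors are then spanned by
	\begin{equation*}
		\partial_\tau-i\tilde T,\qquad\conj{\mathsf{E}},\qquad e^{i\tau\ad\tilde T}\tilde Z_{\bar\alpha},
	\end{equation*}
	because these fields annihilate every $\xi^I\circ F$.
	The form $\Omega=d\xi^0\wedge\dots\wedge d\xi^n\wedge d\xi^\infty$ is annihilated by contraction with $\partial_\tau-i\tilde T$,
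	and on the level sets of $\tau$ it restricts to $\exp(i\tau\cL_{\tilde T})(\Omega|_\cN)$.
	Here $(n+2)\Omega|_\cN$ is the exterior derivative of the tautological $(n+1)$-form on $\cN$.

	Split the complexified tangent bundle into the horizontal lift of $\bC H$ and the lines spanned by
	$\mathsf{E}$, $\conj{\mathsf{E}}$, $\tilde T$, $\partial_\tau$.
	A homogeneous tensor field then becomes a list of weighted tensors on $M$ depending on $\tau$.
	Lie brackets and exterior derivatives are expressed by $\partial_\tau$ and by $\nabla$, its torsion, and its curvature.
	Call a tensor field \emph{universal} if each of its Taylor coefficients in $\tau$ is a universal polynomial expression
	in the Levi form, its inverse, and the covariant derivatives of $A$ and $R$.
	The preceding paragraph shows that the complex structure and the volume form $\Omega\wedge\conj\Omega$ are universal.

	Let $\br_0$ be $\pm\tau$ times the positive $(1,1)$-density determined by $\theta$.
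	That density is defined by volume normalization, so $\mathcal{J}(\br_0)$ is a nonzero universal constant on $\cN$.
	Hence \eqref{eq:iteration} produces a universal $\br$, and $g$ is universal.
	So is $g^{-1}$, because $\mathcal{J}(\br)=1$ on $\cN$.
	The Koszul formula now shows that $\tilde\nabla$, $\Box$, $\bD_I$, and $\bD^I$ have universal coefficients.
	Extending $u$ independently of $\tau$ and restricting \eqref{eq:Pab} to $\tau=0$, we obtain the required expression.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all_weights} (1)]
	In view of part (2), we may assume that $w,w'\in\bN_0$. Then $C_{w,w'}\ne0$.
	On a hypersurface, set
	\begin{equation*}
		P_{w,w'}=\frac{(-2)^k}{C_{w,w'}}\,\cP_{w,w'}.
	\end{equation*}
	By Proposition~\ref{prop:independence}, this operator is independent of $\br$.
	By Lemma~\ref{lem:natural}, it is therefore given by one and the same natural expression for every contact form.
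	It equals $P^0_{w,w'}$ on $\cH$ by Lemma~\ref{lem:constant}.

	We define $P_{w,w'}$ on an abstract integrable CR manifold by this expression.
	Its independence of $\theta$ at a point is an identity that involves only finite jets of the data at that point.
	By the formal Frobenius theorem, the tangential Cauchy--Riemann equations have $n+1$ formal power series solutions
	with independent differentials.
	By Borel's lemma, the structure thus agrees to infinite order at the point with that of a hypersurface in $\bC^{n+1}$.
	The identity holds for the hypersurface, and hence for the given structure.
\end{proof}

\section{Nonexistence for exceptional weights}\label{sec:nonexistence}

Throughout this section, $n\ge2$ and $(w,w')$ is exceptional.

\subsection{Invariant functionals on the Heisenberg group}

Let $\fg\cong\mathfrak{sl}(n+2,\bC)$ be the complexified Lie algebra of $G$.
We regard it as an algebra of linear vector fields in $(\xi,\eta)$, acting by Lie derivatives on weighted tensors over $\cH$.
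It contains
\begin{equation*}
	Y_\alpha=\eta_\alpha\frac{\partial}{\partial\eta_\infty}-\xi^\infty\frac{\partial}{\partial\xi^\alpha},\qquad
	Y^\alpha=\xi^\alpha\frac{\partial}{\partial\xi^0}-\eta_0\frac{\partial}{\partial\eta_\alpha}.
\end{equation*}
On functions, $Y_\alpha$ acts as the derivation with
\begin{equation}\label{eq:Y}
	Y_\alpha z^\beta=-\delta_\alpha^\beta x,\qquad Y_\alpha x=0,\qquad
	Y_\alpha z_\beta=-z_\alpha z_\beta,\qquad Y_\alpha y=-z_\alpha y.
\end{equation}
On $\cE(p,q)$ one adds multiplication by $qz_\alpha$.
The formulae for $Y^\alpha$ are obtained by interchanging $(z^\alpha,x,p)$ and $(z_\alpha,y,q)$.
In particular, for every density $u$,
\begin{equation}\label{eq:Y_origin}
	(Y_\alpha u)(o)=(Y^\alpha u)(o)=0.
\end{equation}

\begin{lem}\label{lem:ell}
	Let $P_0\colon\cE(w,w')\longrightarrow\cE(w-k,w'-k)$ be a $\fg$-invariant operator on $\cH$
	that is a homogeneous polynomial of degree $k$ in $\Delta_b$ and $T$.
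	If $P_0(x^{w+1}y^{w'+n})$ vanishes at $o$, then $P_0=0$.
\end{lem}

\begin{proof}
	By translation invariance, $P_0$ is determined by the functional $\ell(u)=(P_0u)(o)$ on polynomials of degree $2k$.
	This functional is invariant under the unitary group of $h$, so it is determined by its values on invariant polynomials.
	These are the polynomials in $|z|^2$ and $t$, or equivalently in $x$ and $y$.
	Put $\ell_j=\ell(x^{k-j}y^j)$ for $0\le j\le k$.
	By \eqref{eq:Y} and $|z|^2=-x-y$, the following holds in $\cE(w,w')$ for $0\le j\le k-1$, with summation over $\alpha$:
	\begin{equation*}
		Y_\alpha(z^\alpha x^{k-1-j}y^j)=-(n+w'-j)x^{k-j}y^j+(j-w')x^{k-1-j}y^{j+1}.
	\end{equation*}
	Applying $\ell$ and using \eqref{eq:Y_origin}, we get $(n+w'-j)\ell_j=(j-w')\ell_{j+1}$.
	By assumption $\ell_{w'+n}=0$.
	The relations with $j<w'+n$ now give $\ell_j=0$ for all smaller indices,
	and those with $j\ge w'+n$ give $\ell_j=0$ for all larger ones.
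\end{proof}

Let $\cE_\alpha$ be the space of sections of $(T^{1,0}\cH)^*$, and let $\partial_b\chi\in\cE_\alpha$ be the restriction of $d\chi$.
The operator $\partial_b$ commutes with $\fg$.

\begin{lem}\label{lem:forms}
	Let $\mu$ be a linear functional on $\cE_\alpha$ such that $\mu(Y_\beta\omega)=0$ for all $\beta$ and $\omega$.
	Then $\mu(\partial_b\chi)=0$ for every homogeneous polynomial $\chi$ of degree $n+1$ in the two variables $x$, $y$.
	The same holds with $\cE_{\bar\alpha}$, $Y^\beta$, $\bar\partial_b$ in place of $\cE_\alpha$, $Y_\beta$, $\partial_b$.
\end{lem}

\begin{proof}
	We have $\partial_by=0$ and $\partial_bx=-z_\alpha\partial_bz^\alpha$.
	So $\partial_b\chi$ is a linear combination of the forms $\omega_j=x^{n-j}y^j\partial_bx$, $0\le j\le n$.
	By \eqref{eq:Y}, $Y_\alpha\partial_bx=0$ and $Y_\alpha\partial_bz^\beta=-\delta_\alpha^\beta\partial_bx$. Therefore
	\begin{equation*}
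		Y_\alpha(x^{n-j}y^j\partial_bz^\alpha)=(j-n)\omega_j,\qquad
		Y_\alpha(z^\alpha y^{n-1}\partial_bx)=(n-1)\omega_n-\omega_{n-1}.
	\end{equation*}
	The first identity gives $\mu(\omega_j)=0$ for $j<n$. Since $n\ge2$, the second then gives $\mu(\omega_n)=0$.
	The last assertion follows by complex conjugation.
\end{proof}

\subsection{Linearization at the flat structure}

For a small $\varphi\in\cE_{(\alpha\beta)}(1,1)$, let $T^{1,0}_\varphi$ be the span of the vectors
$Z_\alpha+\varphi_{\alpha\beta}Z^\beta$.
The symmetry of $\varphi$ is exactly the condition for partial integrability~\cite[\S1.2]{Mat16},
so no differential equation is imposed on $\varphi$.
The canonical bundle of this structure is $\bC H^\perp\otimes\bigwedge^n(T^{1,0}_\varphi)^*$.
We identify it with the flat one by projecting $T^{1,0}_\varphi$ onto $T^{1,0}\cH$ along $\conj{T^{1,0}\cH}$.
This allows us to use the same density bundles for all $\varphi$.
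The identification is compatible with the action of $G$.

A real density $f\in\cE(1,1)$ generates the contact vector field
\begin{equation*}
	X_f=fT+i(Z^\alpha f)Z_\alpha-i(Z_\alpha f)Z^\alpha.
\end{equation*}
Its local flow $\phi_s$ pulls $T^{1,0}\cH$ back to some $T^{1,0}_{\varphi_s}$.
Since $[X_f,Z_\alpha]\equiv i(Z_\alpha Z_\beta f)Z^\beta$ modulo $T^{1,0}\cH$, we have
\begin{equation}\label{eq:trivial_deformation}
	\frac{d}{ds}\Big|_{s=0}\varphi_s=iDf,\qquad\text{where}\quad(Df)_{\alpha\beta}=Z_\alpha Z_\beta f.
\end{equation}
We also write $(\bar Df)_{\bar\alpha\bar\beta}=Z_{\bar\alpha}Z_{\bar\beta}f$.
As a CR isomorphism from $T^{1,0}_{\varphi_s}$ to the flat structure, $\phi_s$ induces a map of canonical bundles.
This lifts continuously in $s$ to the roots and defines a pullback $\phi_s^*$ on densities.
Let $\cL_fu$ be the derivative of $\phi_s^*u$ at $s=0$, extended complex-linearly in $f$.
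By construction, $(f,u)\longmapsto\cL_fu$ is a $\fg$-equivariant bidifferential operator.
Each $X\in\fg$ induces a contact vector field on $\cH$, whose Hamiltonian we denote by $f_X$.
The map $X\longmapsto f_X$ is equivariant, $\cL_{f_X}u=Xu$, and $Df_X=\bar Df_X=0$.

Let $V\subset\cE(w,w')$ be the space of restrictions to $\cN$ of polynomials of bidegree $(w,w')$ in $(\xi,\eta)$.
It is isomorphic to the irreducible representation of $\fg$ on harmonic polynomials of that bidegree,
which is nontrivial because $(w,w')\ne(0,0)$.
Take bases $\{X_a\}$, $\{X^a\}$ of $\fg$ that are dual under the Killing form, and write $f_a=f_{X_a}$.
The Casimir element $\sum_aX_aX^a$ acts on $V$ by a constant $c\ne0$.

\begin{lem}\label{lem:Casimir}
	For every function $\chi$ on $\cH$ and every $u\in V$,
	\begin{equation*}
		\sum_a\cL_{\chi f_a}(X^au)=c\,\chi u.
	\end{equation*}
\end{lem}

\begin{proof}
	Let $\Psi(\chi,u)$ be the left-hand side.
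	Since $\sum_aX_a\otimes X^a$ is invariant, $\Psi$ commutes with translations and dilations.
	The densities $u$ and $\Psi(\chi,u)$ have the same weight.
	So if $\chi$ and $u$ are homogeneous polynomials, then $\Psi(\chi,u)$ is homogeneous of degree $\deg\chi+\deg u$,
	and it vanishes at $o$ unless both are constant.
	Now $V$ is spanned by homogeneous polynomials, $\Psi$ is a differential operator in $\chi$, and $\Psi(1,u)=cu$.
	It follows that $\Psi(\chi,u)(o)=c\,\chi(o)u(o)$ in general. Translation gives the identity at every point.
\end{proof}

For $\omega\in\cE_\alpha$ and $f\in\cE(1,1)$, define
\begin{equation*}
	B(\omega,f)_{\alpha\beta}=f\nabla_{(\alpha}\omega_{\beta)}+2\omega_{(\alpha}\nabla_{\beta)}f\in\cE_{(\alpha\beta)}(1,1).
\end{equation*}
When $\theta$ is replaced with $e^\Upsilon\theta$, the derivative $\nabla_\alpha\omega_\beta$ changes by
$-2\Upsilon_{(\alpha}\omega_{\beta)}$ and $\nabla_\alpha f$ changes by $\Upsilon_\alpha f$; see~\cite[\S2]{GG}.
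Thus $B$ is independent of $\theta$, and hence $\fg$-equivariant.
The same formula with barred indices defines $\bar B(\omega,f)$ for $\omega\in\cE_{\bar\alpha}$.
Because $Df_a=\bar Df_a=0$, the Leibniz rule gives
\begin{equation}\label{eq:B}
	D(\chi f_a)=B(\partial_b\chi,f_a),\qquad\bar D(\chi f_a)=\bar B(\bar\partial_b\chi,f_a).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:all_weights} (3)]
	Let $P\colon\cE(w,w')\longrightarrow\cE(w-k,w'-k)$ be natural and CR-invariant on partially integrable CR manifolds,
	and let $P_\varphi$ be the operator of $T^{1,0}_\varphi$.
	Its coefficients are smooth functions of a finite jet of $\varphi$, so we can write
	\begin{equation*}
		\frac{d}{ds}\Big|_{s=0}P_{s\psi}u=P'(\psi,u)+P''(\bar\psi,u)
	\end{equation*}
	with complex-bilinear $P'$ and $P''$.
	The operator $P$ commutes with CR isomorphisms.
	Applying this to the elements of $G$ near the identity, we see that $P_0$, $P'$, and $P''$ are $\fg$-equivariant.
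	Applying it to $\phi_s$, we get $P_{\varphi_s}\phi_s^*=\phi_s^*P_0$.

	The elements of $V$ are polynomials of degree at most $2w+2w'<2k$, so $P_0V=0$.
	Differentiating the last identity by means of \eqref{eq:trivial_deformation}, we therefore obtain
	\begin{equation}\label{eq:Ward}
		iP'(Df,u)-iP''(\bar Df,u)=-P_0\cL_fu,\qquad u\in V.
	\end{equation}
	This is derived for real $f$, and it holds for complex $f$ by linearity.

	Let $\sigma=x^wy^{w'}\in V$, which is the restriction of $(\xi^\infty)^w(\eta_0)^{w'}$.
	It is annihilated by all $Y_\alpha$ and $Y^\alpha$.
	Hence so is the element $\sum_af_a\otimes X^a\sigma$ of $\cE(1,1)\otimes V$.
	Define functionals on $\cE_\alpha$ and $\cE_{\bar\alpha}$ by
	\begin{equation*}
		\mu'(\omega)=\sum_aP'\bigl(B(\omega,f_a),X^a\sigma\bigr)(o),\qquad
		\mu''(\omega)=\sum_aP''\bigl(\bar B(\omega,f_a),X^a\sigma\bigr)(o).
	\end{equation*}
	By the equivariance of $P'$ and $B$, the number $\mu'(Y_\beta\omega)$ is the value at $o$ of
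	$Y_\beta\sum_aP'(B(\omega,f_a),X^a\sigma)$. This is zero by \eqref{eq:Y_origin}.
	Likewise $\mu''(Y^\beta\omega)=0$.
	Lemma~\ref{lem:forms} now shows that $\mu'(\partial_b\chi)=\mu''(\bar\partial_b\chi)=0$ for $\chi=xy^n$.

	Substitute $f=\chi f_a$ and $u=X^a\sigma$ into \eqref{eq:Ward}, sum over $a$, and evaluate at $o$.
	By \eqref{eq:B} and Lemma~\ref{lem:Casimir}, the result is
	\begin{equation*}
		0=i\mu'(\partial_b\chi)-i\mu''(\bar\partial_b\chi)=-c\,\bigl(P_0(x^{w+1}y^{w'+n})\bigr)(o).
	\end{equation*}
	Since $c\ne0$, Lemma~\ref{lem:ell} implies that $P_0=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:GJMS}]
	The weight $(w,w)$ with $w=(k-n-1)/2$ is exceptional exactly when $k>n+1$ and $k\not\equiv n\pmod2$.
	The theorem thus follows from Theorem~\ref{thm:all_weights} and the observations in Subsection~\ref{subsec:basic}.
\end{proof}

\begin{rem}
	The proof of part (3) shows where the three cases of existence escape the obstruction.
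	For $(w,w')=(0,0)$, the constant $c$ is zero.
	For $n=1$, the second identity in the proof of Lemma~\ref{lem:forms} says nothing about $\omega_n$.
	For an operator defined only on integrable structures, $P'(\psi,\cdot)$ makes sense only for
	integrable infinitesimal deformations $\psi$, whereas we have used $\psi=B(\omega,f_a)$ with forms $\omega$
	that are not $\partial_b$-closed.
\end{rem}

\end{document}
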